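\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\sph}{\mathbb S}
\newcommand{\CC}{\mathscr C}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\cH}{\mathrm{c}H}
\newcommand{\ii}{\mathbf i}
\newcommand{\veps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Differentiable homeomorphisms onto double suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a non-simply connected PL homology sphere of dimension $n-2\geq3$. Its double suspension $\Sigma^2H$ is a polyhedron that is homeomorphic, but not bi-Lipschitz homeomorphic, to the sphere $\sph^n$. We determine how differentiable a parametrization of $\Sigma^2H$ by the sphere can be. Assume that $n\geq6$, or that $n=5$ and the Rochlin invariant of $H$ vanishes. We prove: \emph{there exists a homeomorphism $\sph^n\to\Sigma^2H$ of class $\CC^s$ if and only if $s<n$}. In particular, there exists a Lipschitz one. The hypothesis on the Rochlin invariant is necessary: if it fails, no homeomorphism $\sph^5\to\Sigma^2H$ is of class $\CC^4$. The construction adds up collapsing maps of the kind used by Fernando and Ghiloni to approximate maps into polyhedra.
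\end{abstract}

\maketitle

\section{Introduction, main theorems and corollaries}\label{s1}

Many homeomorphisms of geometric topology are produced by infinite processes that give no control on their regularity. It is natural to ask whether the lack of regularity comes from the proofs or from the spaces themselves. This article studies the question for homeomorphisms from a sphere onto a polyhedron.

If injectivity is not required, the singularities of a polyhedron cause no loss of regularity at all.

\begin{thm}[Fernando--Ghiloni \cite{FG}]\label{fg}
Each continuous map from a locally compact subset of a Euclidean space to a locally compact polyhedron $P$ can be approximated by $\CC^\infty$ maps with values in $P$.
\end{thm}

The key to Theorem \ref{fg} is a `shrink-widen' construction that collapses a neighborhood of each simplex into that simplex. After the collapse, the way in which the simplices are fitted together can no longer be detected by derivatives. The resulting maps are never injective when the domain is a manifold of positive dimension. See \cite{Cb} for approximations that preserve the image, and \cite{FGP} for smooth triangulations, in which the polyhedron is the domain.

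The classical test for the injective problem is provided by the double suspension theorem.

\begin{thm}[Cannon \cite{Ca}, Edwards \cite{Ed}]\label{dst}
If $H$ is a homology sphere of dimension $n-2$, then $\Sigma^2H$ is homeomorphic to $\sph^n$.
\end{thm}

Suppose that $H$ is not simply connected. Siebenmann and Sullivan \cite{SS} observed that no homeomorphism as in Theorem \ref{dst} is bi-Lipschitz. Their argument shows that a homeomorphism $\Sigma^2H\to\sph^n$ cannot be H\"older of exponent greater than $1/(n-2)$, see \cite[\S21]{PW}. The problem of finding out how regular these homeomorphisms can be goes back to \cite{SS}; see also \cite{HS,Se}. For a related wild object, Bing's involution of $\sph^3$, H\"older continuity is impossible \cite{FS}, although wild involutions in $W^{1,p}$ exist for $p<2$ \cite{OP}.

We deal with the direction $\sph^n\to\Sigma^2H$. We know of no published result that provides such a homeomorphism with H\"older or Sobolev regularity, let alone a differentiable one. We show that it can have $n-1$ derivatives, and we find the exact threshold.

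\subsection{Differentiable homeomorphisms}

Let $s\geq1$ be a real number and write $s=k+\alpha$ with $k\in\Z$ and $0\leq\alpha<1$. Class $\CC^s$ means class $\CC^{k,\alpha}$, and \emph{smooth} means $\CC^\infty$. A map from a smooth manifold to a polyhedron $P\subset\R^N$ is of class $\CC^s$ if it is so as a map to $\R^N$. A \emph{$\CC^s$ homeomorphism} is a homeomorphism of class $\CC^s$. Its inverse is only required to be continuous.

\emph{Throughout the article $n\geq5$, and $H\subset\R^q$ is a polyhedron that is a closed PL manifold with the integral homology of $\sph^{n-2}$.} If $n=5$, we denote by $\mu(H)\in\Z/2$ the Rochlin invariant of $H$. Fix a triangle $\Delta\subset\R^2$ with the origin in its interior. The \emph{double suspension} of $H$ is the polyhedron
\[
\Sigma^2H:=\{(\rho x,(1-\rho)y,\rho):\ x\in H,\ y\in\partial\Delta,\ 0\leq\rho\leq1\}\subset\R^q\times\R^2\times\R.
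\]

Our first theorem is the following.

\begin{thm}\label{main1}
Assume that $n\geq6$, or that $n=5$ and $\mu(H)=0$. Then for each $s<n$ there exists a $\CC^s$ homeomorphism $\sph^n\to\Sigma^2H$.
\end{thm}

Such a homeomorphism is Lipschitz, so it is H\"older of every exponent and belongs to every space $W^{1,p}$. We also obtain an injective counterpart of Theorem \ref{fg} for these polyhedra.

\begin{cor}\label{approx}
Under the hypotheses of Theorem \ref{main1}, for each $s<n$ every homeomorphism $\sph^n\to\Sigma^2H$ is a uniform limit of $\CC^s$ homeomorphisms.
\end{cor}

\subsection{Sharpness}

Neither the bound on $s$ nor the hypothesis on $\mu(H)$ can be removed.

\begin{thm}\label{main2}
Let $h:\sph^n\to\Sigma^2H$ be a homeomorphism.
\begin{itemize}
\item[(i)] If $H$ is not simply connected, then $h$ is not of class $\CC^{n-1,1}$.
\item[(ii)] If $n=5$ and $\mu(H)=1$, then $h$ is not of class $\CC^{3,1}$.
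\end{itemize}
\end{thm}

Putting both theorems together, we deduce:

\begin{cor}
Assume that $H$ is not simply connected.
\begin{itemize}
\item[(i)] If $n\geq6$, a $\CC^s$ homeomorphism $\sph^n\to\Sigma^2H$ exists if and only if $s<n$.
\item[(ii)] If $n=5$ and $4\leq s<5$, it exists if and only if $\mu(H)=0$.
\end{itemize}
\end{cor}

\begin{remark}
One case remains incomplete. If $n=5$ and $\mu(H)=1$, as for the Poincar\'e sphere, we prove only the upper bound in Theorem \ref{main2}(ii). In addition, we make no claim about the regularity of the inverse maps, or about the question of quasisymmetric equivalence raised in \cite{SS}.
\end{remark}

\subsection{A by-product on level sets}

Let $\cH:=(H\times[0,\infty))/(H\times\{0\})$ be the open cone over $H$. It is not a manifold if $H$ is not simply connected. By Sard's theorem, almost every level set of a $\CC^n$ function on $\R^n$ is a manifold. Below class $\CC^n$ this can fail for every level set, even for a trivial fibration.

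\begin{cor}\label{fibration}
Under the hypotheses of Theorem \ref{main1}, for each $s<n$ there exists a homeomorphism $\R^n\to\cH\times\R$ whose second component is a $\CC^s$ function.
\end{cor}

\subsection{The method and its sources}

We apply the principle of \cite{FG} along the suspension circle. We construct a $\CC^s$ `staircase' function that is constant near all the points of the circle outside a Cantor set. Any wild modification can be carried out on its steps without affecting its derivatives. On the steps we place further staircases and we perform Bing shrinks \cite{Bi}. Each staircase is far from injective. However, all of them are monotone in the same variable, so a rapidly convergent convex combination of them is strictly monotone and still of class $\CC^s$.

The staircase is a variant of Whitney's example \cite{Wh}. The idea of gaining derivatives by a change of coordinates that increases the dimension of a singular set appears in Harrison's work \cite{Ha}. Smooth homeomorphisms with degenerate derivative between smooth manifolds were studied by Scharlemann and Siebenmann \cite{ScS}. Lemma \ref{flat} uses Lieberman's implicit regularization \cite{Li}. The knot-theoretic argument behind Theorem \ref{main2}(ii) goes back to Siebenmann \cite{S1}.

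\subsection{Structure of the article}
Section \ref{s2} contains a shrinking lemma and a self-similar resolution of $\Sigma^2H$. In Section \ref{s3} we construct the staircase and we prove Theorem \ref{main1} and Corollaries \ref{approx} and \ref{fibration}. Theorem \ref{main2} is proved in Section \ref{s4}.

\section{Preliminaries on cell-like maps}\label{s2}

A proper surjective map is \emph{cell-like} if its fibers are cell-like compacta. The intersection of a decreasing sequence of contractible compacta is cell-like. We denote by $d$ a metric on any compact manifold, and also the uniform distance between maps. We use the following three results.

\begin{itemize}
\item[(A)] \cite[Approximation Theorem A]{S2} A cell-like map between closed topological manifolds of the same dimension $\geq5$ is a uniform limit of homeomorphisms.
\item[(B)] \cite[Thm.5.1]{EK} Let $K,K'$ be compact subsets of a closed topological manifold, with $K$ in the interior of $K'$, and let $\delta>0$. Each homeomorphism close enough to the identity agrees on $K$ with a homeomorphism that is $\delta$-close to the identity and is isotopic to the identity by an isotopy supported in $K'$.
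\item[(C)] \cite[Thm.1 and \S5]{Mu} Let $N$ be a smooth manifold without boundary of dimension $\geq5$. A homeomorphism of $N$ that is isotopic to the identity by a compactly supported isotopy is a uniform limit of compactly supported diffeomorphisms.
\end{itemize}

\begin{lem}\label{shrink}
Let $F:M\to X$ be a cell-like map between closed topological $n$-manifolds, where $M$ is smooth. Let $V\subset X$ be an open set that contains every point whose fiber is not a singleton, and let $\veps>0$. Then there exists a diffeomorphism $\phi$ of $M$, with compact support in $F^{-1}(V)$, such that $d(F\circ\phi,F)<\veps$ and all the fibers of $F\circ\phi$ have diameter $<\veps$.
\end{lem}
\begin{proof}
The set $K_0:=\{x:\diam F^{-1}(x)\geq\veps\}$ is a compact subset of $V$. Choose compact sets $K_0\subset K_1\subset K_2\subset K_3\subset V$, each contained in the interior of the next one. By compactness there is $\delta\in(0,\veps/3)$ such that:
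\begin{itemize}
\item the closed $\delta$-neighborhoods of $K_1$ and $K_3$ lie in $K_2$ and $V$, respectively;
\item $\diam F^{-1}(B(x,3\delta))<\veps$ for each $x\notin K_1$.
\end{itemize}
Let $\eta>0$ be such that (B), for $K_2$, $K_3$ and $\delta$, applies to all the homeomorphisms $\eta$-close to the identity. By (A), choose a homeomorphism $g_1:M\to X$ with $d(g_1,F)<\min\{\delta,\eta/2\}$. Next choose $\delta'\in(0,\eta/2)$ such that $g_1^{-1}$ maps balls of radius $\delta'$ to sets of diameter $<\veps$, and a homeomorphism $g_2$ with $d(g_2,F)<\delta'$. Let $\theta$ be the homeomorphism provided by (B) that agrees with $g_2\circ g_1^{-1}$ on $K_2$, and set $\psi:=g_1^{-1}\circ\theta\circ g_1$. Then $d(F\circ\psi,F)<3\delta$.

If $x\in K_1$, then $\psi=g_1^{-1}\circ g_2$ on $F^{-1}(x)$, so $\psi(F^{-1}(x))\subset g_1^{-1}(B(x,\delta'))$. If $x\notin K_1$, then $\psi(F^{-1}(x))\subset F^{-1}(B(x,3\delta))$. In both cases $\diam\psi(F^{-1}(x))<\veps$. By compactness, these inequalities persist under small uniform perturbations of $\psi$.

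The map $\psi$ is isotopic to the identity by an isotopy supported in $g_1^{-1}(K_3)\subset F^{-1}(V)$. By (C) we may therefore replace it by a diffeomorphism with compact support in $F^{-1}(V)$. Its inverse is the required $\phi$.
\end{proof}

We now fix a model for the double suspension. Let $\T:=\R/\Z$ and $X_0:=\cH\times\R$. We write the points of $X_0$ as $(p,r,t)$, where $p\in H$ is irrelevant if $r=0$, and we identify $\{r=0\}$ with $\R$. For integers $k\geq0$ and $b$ define
\[
\beta_{k,b}:X_0\to X_0,\quad(p,r,t)\mapsto(p,2^{-k}r,2^{-k}(t+b)).
\]
Let $X$ be the space obtained by gluing $\cH\times\T$ to $H\times\C$ through $(p,r,t)\sim(p,r^{-1}e^{2\pi it})$ for $r>0$. We put $r=\infty$ on $H\times\{0\}$ and $\Gamma:=\{r=0\}=\T$. The space $X$ is homeomorphic to $\Sigma^2H$, so it is a closed topological manifold by Theorem \ref{dst}. A smooth structure on $H$ induces one on $X\setminus\Gamma=H\times\C$.

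\begin{lem}\label{model}
Assume that $n\geq6$, or that $n=5$ and $\mu(H)=0$. There exist a smooth structure on $H$ compatible with its PL structure, a smooth manifold $M_0$ diffeomorphic to $\R^n$, orientation-preserving diffeomorphisms $\sT,\sE$ of $M_0$ and a cell-like map $f_0:M_0\to X_0$ such that:
\begin{itemize}
\item[(i)] $f_0$ is a diffeomorphism over $\{r>0\}$.
\item[(ii)] $f_0\circ\sE^k\circ\sT^b=\beta_{k,b}\circ f_0$ for all $k\geq0$ and $b\in\Z$.
\item[(iii)] The manifold $M$ obtained by gluing $M_0/\sT$ to $H\times\C$ by means of $f_0$ is diffeomorphic to $\sph^n$.
\end{itemize}
\end{lem}
\begin{proof}
If $n\geq6$, by Kervaire \cite{Ke} there is a compatible smooth structure for which $H$ bounds a compact contractible smooth manifold. If $n=5$, we give $H$ its unique smooth structure; it bounds a compact contractible topological manifold by Freedman \cite[Thm.$1.4'$]{Fr}. Let $\widehat A$ be the interior of this manifold, and let $H\times(0,\infty)\subset\widehat A$ be an open collar of its end, with coordinates $(p,r)$. Put $A:=\widehat A\setminus\{r>1\}$, which is compact and contractible.

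Let $e$ be a homeomorphism of $\widehat A$ that smoothly reparametrizes $r$, is the identity outside $\{r>1/4\}$, and is given by $e(p,r)=(p,r/2)$ for $r\geq3/4$. Define $M_0:=\widehat A\times\R$, $\sT(x,t):=(x,t+1)$ and $\sE_0(x,t):=(e(x),t/2)$.

\noindent{\sc Step I.} \emph{The smooth structure and the map $\sE$.} If $n\geq6$, we take the product structure and $\sE:=\sE_0$.

If $n=5$, we use smoothing theory \cite[Essays I and IV]{KS}. On a topological $5$-manifold $N$, the only obstruction to extending a smooth structure given near a closed set $Y$ lies in $H^4(N,Y;\Z/2)$. The extensions are classified, up to isotopy relative to $Y$, by $H^3(N,Y;\Z/2)$. For $N=\widehat A\times\T$ and $Y=\{r\geq1/4\}$, the obstruction is the pull-back of the Kirby--Siebenmann invariant of $A$, which equals $\mu(H)=0$ \cite[\S10.2B]{FQ}. Choose an extension and lift it to $M_0$. The map $\sE_0$ induces a homeomorphism $M_0/\sT^2\to M_0/\sT$ that is a diffeomorphism near $\{r\geq1\}$. As
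\[
H^3(A\times\T,H\times\T;\Z/2)\cong H_2(A\times\T;\Z/2)=0,
\]
this homeomorphism is isotopic to a diffeomorphism relative to $\{r\geq1\}$. Let $\sE$ be the lift of the latter that equals $\sE_0$ on $\{r\geq1\}$.

In both cases $\sE\circ\sT^2=\sT\circ\sE$, so there is $c>0$ such that $|t\circ\sE-t/2|\leq c$ on $M_0$. The manifold $M_0$ is contractible and simply connected at infinity, hence diffeomorphic to $\R^n$ by Stallings \cite{St}.

\noindent{\sc Step II.} \emph{The map $f_0$.} Let $P:=\bigcap_{k\geq0}\sE^k(A\times\R)$. If $x\notin P$, then for all large $k$ we have $\sE^{-k}(x)=(p,r,t)$ with $r>1$. We set $f_0(x):=(p,2^{-k}r,2^{-k}t)$, which does not depend on $k$. This defines a diffeomorphism of $M_0\setminus P$ onto $\{r>0\}\subset X_0$.

The functions $t_k:=2^{-k}t\circ\sE^{-k}$ satisfy $|t_{k+1}-t_k|\leq2^{-k}c$ and $t_k\circ\sT=t_k+1$. They converge uniformly to a function $t_\infty$ with $|t_\infty-t|\leq2c$. For $x\in P$ let $f_0(x)$ be the point $t_\infty(x)$ of $\{r=0\}$. Then $f_0$ is continuous and proper, and it satisfies (i) and (ii). The fiber over a point $a$ of $\{r=0\}$ is the intersection of the decreasing sequence of contractible compacta
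\[
\sE^k(A\times[2^ka-2c,2^ka+2c]).
\]
Thus $f_0$ is cell-like.

Finally, $M=(A\times\T)\cup(H\times\{|z|\leq1\})$ is the boundary of the product of $A$ with a $2$-disc, so it is a homotopy sphere. If $n\geq6$, it bounds a contractible smooth manifold and is therefore diffeomorphic to $\sph^n$. If $n=5$, every smooth homotopy sphere is standard. See \cite[\S9]{Mi} for both facts.
\end{proof}

We denote by $f:M\to X$ the cell-like map induced by $f_0$. It is a diffeomorphism over $X\setminus\Gamma$.

\section{Proofs of Theorem \ref{main1} and Corollaries \ref{approx} and \ref{fibration}}\label{s3}

We need two tools:
\begin{itemize}
\item an injective version of the shrink-widen map for smooth triangulations (\S\ref{ss:flat}),
\item a self-similar staircase along the suspension circle (\S\ref{ss:stair}).
\end{itemize}
They are combined in \S\ref{ss:proof}. \emph{Fix $s\in[1,n)$ for the whole section.}

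\subsection{An injective shrink-widen map}\label{ss:flat}

\begin{lem}\label{flat}
Let $\Phi:|K|\to N$ be a smooth triangulation of a closed smooth manifold and let $k\geq1$ be an integer. Then there exists a $\CC^k$ homeomorphism $\Psi:N\to|K|$.
\end{lem}
\begin{proof}
Embed $N$ in some $\R^m$ and let $\nu$ be a smooth tubular retraction onto $N$. We identify $|K|$ with $N$ through the bi-Lipschitz map $\Phi$. Let $\lambda_v$ be the barycentric coordinate of the vertex $v$, and let $\vartheta$ be a smooth probability density supported in the unit ball of $\R^m$. For small $\veps>0$ define
\[
\Lambda_v(x,a):=\int\lambda_v(\nu(x+\veps ay))\,\vartheta(y)\,dy\qquad(x\in N,\ 0\leq a\leq2).
\]
Below, the constants in $O(\veps)$ depend only on $\Phi$, $\nu$ and $\vartheta$.

The function $\Lambda_v$ is $O(\veps)$-Lipschitz in $a$. Hence the equation $a=\Lambda_v(x,a)$ has a unique solution $a_v(x)$, which is continuous in $x$ and satisfies $a_v=(1+O(\veps))\lambda_v$. For $a>0$ the function $\Lambda_v$ is smooth, and its derivatives of order $l\geq1$ are bounded by $C_{l,\veps}a^{1-l}$. By implicit differentiation, $a_v$ is smooth on $\{\lambda_v>0\}$ and $|D^la_v|\leq C'_{l,\veps}a_v^{1-l}$ there. Consequently $a_v^{k+1}$ is of class $\CC^k$ on $N$, and so is
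\[
\Psi:=\frac{\sum_va_v^{k+1}v}{\sum_va_v^{k+1}}:N\to|K|.
\]
This map sends each open simplex $\sigma^0$ into itself, so $\Psi|_{\sigma^0}:\sigma^0\to\sigma^0$ is proper. It is enough to show that this restriction is a local diffeomorphism, for it is then a covering of a cell, hence a bijection.

Let $x\in\sigma^0$ and let $\xi\neq0$ be a vector parallel to $\sigma$. Put $\|\xi\|_x:=\max_w|\xi\lambda_w|/\lambda_w(x)$, where $w$ runs over the vertices of $\sigma$. Note that $|\xi|\leq C\|\xi\|_x$. We claim: \emph{for each vertex $v$ of $\sigma$},
\begin{equation}\label{log}
\xi\log a_v=\xi\log\lambda_v+O(\veps)\|\xi\|_x.
\end{equation}

Let $x':=x+\veps a_v(x)y$ with $|y|\leq1$, and suppose that $\nu(x')$ lies in the interior of a top-dimensional simplex $\sigma'$. If $w$ is a vertex of $\sigma$ that is not in $\sigma'$, then $\lambda_w(\nu(x'))=0$, so $\lambda_w(x)=O(\veps)\lambda_v(x)$. In particular $v\in\sigma\cap\sigma'$. It also follows that there are a point $x_0\in\sigma\cap\sigma'$ and a vector $\xi_0$ parallel to $\sigma\cap\sigma'$ such that
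\[
|x-x_0|=O(\veps)\lambda_v(x),\qquad|\xi-\xi_0|=O(\veps)\lambda_v(x)\|\xi\|_x.
\]
Let $\ell$ be a fixed smooth extension to $N$ of $\lambda_v|_{\sigma'}$. Then $d(\ell\circ\nu)_{x_0}(d\Phi_{x_0}\xi_0)=\xi_0\lambda_v$, and therefore
\[
d(\lambda_v\circ\nu)_{x'}(d\Phi_x\xi)=d(\ell\circ\nu)_{x'}(d\Phi_x\xi)=\xi\lambda_v+O(\veps)\lambda_v(x)\|\xi\|_x.
\]
Integrating in $y$, we get the same estimate for $\xi\Lambda_v$ at $(x,a_v(x))$. As $\xi a_v=\xi\Lambda_v/(1-\partial_a\Lambda_v)$, the claim follows.

Suppose that $d\Psi_x(\xi)=0$. Then the numbers $\xi\log a_v$ have a common value $c$. Average \eqref{log} with the weights $\lambda_v(x)$. Since $\sum_v\xi\lambda_v=0$, we obtain $c=O(\veps)\|\xi\|_x$. Now \eqref{log} gives $\|\xi\|_x=O(\veps)\|\xi\|_x$, which is impossible if $\veps$ is small.
\end{proof}

\subsection{A self-similar staircase}\label{ss:stair}

We keep the notation of Lemma \ref{model}. Set
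\[
R:=\{r\leq1,\ 0\leq t\leq1\}\subset X_0,\qquad Q:=f_0^{-1}(R),\qquad O:=f_0^{-1}(\{r<1,\ 0<t<1\}).
\]
The set $Q$ is compact. The open set $O$ is connected, because $f_0$ is proper and has connected fibers. Functions of $(r,t)$ will be regarded as functions on $X_0$.

\begin{prop}\label{stair}
There exist a Cantor set $C\subset(0,1)\subset\{r=0\}$, a continuous function $w(r,t)$ and a continuous map $F_0:M_0\to X_0$ such that:
\begin{itemize}
\item[(i)] $w$ is nondecreasing in $t$, equals $0$ for $t\leq0$ and equals $1$ for $t\geq1$. It is smooth on $\{r>0\}$ and constant near each point $(0,t)$ with $t\notin C$.
\item[(ii)] $F_0$ maps $Z:=F_0^{-1}(C)\subset O$ bijectively onto $C$. On $M_0\setminus Z$ we have $F_0=f_0\circ\gamma$, where $\gamma:M_0\setminus Z\to M_0\setminus f_0^{-1}(C)$ is a diffeomorphism that is the identity outside a compact subset of $O$.
\item[(iii)] $w\circ F_0$ is of class $\CC^s$.
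\end{itemize}
\end{prop}
\begin{proof}
\noindent{\sc Step I.} \emph{Two families of discs.} Identify $M_0$ with $\R^n$ and let $D$ be a closed round ball with $Q$ in its interior. For small $\kappa>0$, the set $O$ contains at least a fixed multiple of $\kappa^{-n}$ disjoint translates of $\kappa D$. As $s<n$, we can choose $\kappa\in(0,1)$ and maps $S_i(x)=\kappa x+c_i$, for $i=1,\ldots,L$, such that the balls $S_i(D)$ are pairwise disjoint subsets of $O$ and
\begin{equation}\label{room}
L\kappa^s>1.
\end{equation}

Let $m\geq1$ be an integer such that $f_0(D)\subset\{r\leq m,\ |t|\leq m\}$, and choose $k$ with $2^k>3m(L+1)$. Put $\beta_i:=\beta_{k,3mi}$ and $B_i:=\sE^k\circ\sT^{3mi}$, so that $f_0\circ B_i=\beta_i\circ f_0$. The sets $B_i(D)$ are also pairwise disjoint subsets of $O$. All the embeddings $S_i,B_i:D\to O$ preserve orientation and $O$ is connected. By the disc theorem \cite{Pa}, there is a diffeomorphism $\Theta$ with compact support in $O$ such that
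\[
\Theta\circ S_i=B_i\ \text{ on $D$, for each $i$}.
\]
For a word $\ii$ in the letters $1,\ldots,L$, of length $|\ii|$, we denote by $S_\ii,B_\ii,\beta_\ii$ the corresponding compositions. Define the Cantor sets
\[
Z:=\bigcap_j\bigcup_{|\ii|=j}S_\ii(Q),\qquad C:=\bigcap_j\bigcup_{|\ii|=j}\beta_\ii(R).
\]

\noindent{\sc Step II.} \emph{The map $F_0$.} Let $\gamma_0:=\id$. Define $\gamma_{j+1}$ to be $B_i\circ\gamma_j\circ S_i^{-1}$ on $S_i(D)$, for each $i$, and $\Theta$ elsewhere. The following facts hold by induction on $j$:
\begin{itemize}
\item $\gamma_j$ is a diffeomorphism with compact support in $O$;
\item $\gamma_j$ maps $S_\ii(Q)$ onto $B_\ii(Q)=f_0^{-1}(\beta_\ii(R))$ whenever $|\ii|\leq j$;
\item $\gamma_{j+1}=\gamma_j$ outside $\bigcup_{|\ii|=j}S_\ii(Q)$.
\end{itemize}
Thus, off $Z$ the sequence $\gamma_j$ is locally eventually constant. Its limit is a diffeomorphism $\gamma:M_0\setminus Z\to M_0\setminus f_0^{-1}(C)$. The diameters of the sets $\beta_\ii(R)$ tend to zero as $|\ii|\to\infty$, so $f_0\circ\gamma_j$ converges uniformly to a map $F_0$. It sends each point of $Z$ to the point of $C$ with the same address. This proves (ii). In addition, $F_0(Q)=R$ and
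\begin{equation}\label{ss1}
F_0\circ S_i=\beta_i\circ F_0\ \text{ on $D$}.
\end{equation}

\noindent{\sc Step III.} \emph{The function $w$.} Let $\mathcal W$ be the set of continuous functions $u(r,t)$ that are nondecreasing in $t$, equal $0$ for $t\leq0$ and equal $1$ for $t\geq1$. It is complete for the uniform distance. Choose a smooth $w_0\in\mathcal W$ that depends only on $t$, and a smooth function $\chi(r)$ with values in $[0,1]$ that equals $1$ for $r\leq1/2$ and $0$ for $r\geq1$. The operator
\[
u\mapsto(1-\chi)w_0+\frac{\chi}{L}\sum_{i=1}^Lu\circ\beta_i^{-1}
\]
maps $\mathcal W$ to itself. It contracts distances by the factor $1/L$, because the intervals $\beta_i([0,1])$ are pairwise disjoint. Let $w$ be its fixed point.

We have $w=w_0$ for $r\geq1$, and $\beta_i^{-1}$ multiplies $r$ by $2^k$. By induction, $w$ is smooth on $\{r>0\}$. Moreover,
\begin{equation}\label{ss2}
w\circ\beta_i=\frac{i-1+w}{L}\ \text{ on a neighborhood of $R$}.
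\end{equation}
If $t$ lies in none of the intervals $\beta_i([0,1])$, the fixed point equation shows that $w$ is constant near $(0,t)$. Applying \eqref{ss2} finitely many times, we get the same for each $t\notin C$. This proves (i).

\noindent{\sc Step IV.} \emph{Regularity.} By (i), (ii) and Lemma \ref{model}(i), the function $v:=w\circ F_0$ is smooth on $M_0\setminus Z$. By \eqref{ss1} and \eqref{ss2}, $v\circ S_i=(i-1+v)/L$ on $Q$.

Let $\zeta$ be a smooth function with compact support in $O$ that equals $1$ near $Z$, and put $u:=\zeta v$. Then $v-u$ is smooth. The function
\[
\psi:=u-\frac1L\sum_{i=1}^Lu\circ S_i^{-1}
\]
has compact support in $O$, is smooth off $Z$, and equals the constant $(i-1)/L$ near $S_i(Z)$. So it is smooth everywhere. Iterating its definition, we obtain
\[
u=\sum_{j\geq0}\psi_j,\qquad\psi_j:=L^{-j}\sum_{|\ii|=j}\psi\circ S_\ii^{-1}.
\]
The summands of $\psi_j$ have disjoint supports, so $\|\psi_j\|_{\CC^l}\leq C_l(L\kappa^l)^{-j}$ for each integer $l\geq0$. By interpolation, $\|\psi_j\|_{\CC^s}\leq C_s(L\kappa^s)^{-j}$. By \eqref{room} the series converges in $\CC^s$, as required.
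\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{ss:proof}

By Lemma \ref{model}(iii) it is enough to construct a $\CC^s$ homeomorphism $M\to\Sigma^2H$. We split the argument into four steps.

\noindent{\sc Step I.} \emph{Small copies of the staircase.} Let $I=2^{-k}[b,b+1]$, with $k\geq1$, be a dyadic arc of $\Gamma$. Let $R_I$ and $C_I$ be the images in $X$ of $\beta_{k,b}(R)$ and $\beta_{k,b}(C)$. Define $f_I:M\to X$ to be the map induced by $\beta_{k,b}\circ F_0\circ(\sE^k\circ\sT^b)^{-1}$ on $f^{-1}(R_I)$, and to be $f$ elsewhere.

Let $\tau_I(r,t)$ be the function that equals $w\circ\beta_{k,b}^{-1}$ for $2^{-k}b\leq t\leq2^{-k}b+1$ and satisfies $\tau_I(r,t+1)=\tau_I(r,t)+1$. It induces a map $\{r<\infty\}=\cH\times\T\to\T$, which we also denote by $\tau_I$. By Proposition \ref{stair}:
\begin{itemize}
\item $\tau_I$ is nondecreasing in $t$ and increases by $1$ across $I$, for each $r\geq0$;
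\item $\tau_I$ is constant near each point of $\Gamma\setminus C_I$;
\item $\tau_I\circ f_I$ is of class $\CC^s$ on $M_0/\sT$.
\end{itemize}

Let $F:M\to X$ be continuous and let $Y\subset\Gamma$ be compact and nowhere dense in $\Gamma$. We call the pair $(F,Y)$ \emph{admissible} if the fibers of $F$ over $Y$ are singletons and $F=f\circ g$ on $M\setminus F^{-1}(Y)$ for some diffeomorphism
\[
g:M\setminus F^{-1}(Y)\to M\setminus f^{-1}(Y).
\]
In that case $F$ is cell-like and is a diffeomorphism over $X\setminus\Gamma$. The pairs $(f,\varnothing)$ and $(f_I,C_I)$ are admissible.

\noindent{\sc Step II.} \emph{Inserting staircases and shrinking.} Let $J_1,J_2,\ldots$ be a basis of nonempty open arcs of $\Gamma$. Starting from $(h_0,Y_0):=(f,\varnothing)$, we construct dyadic arcs $I_j\subset J_j$ and admissible pairs $(h_j,Y_j)$ with $Y_j=Y_{j-1}\cup C_{I_j}$. Writing $\tau_j:=\tau_{I_j}$, we require:
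\begin{itemize}
\item[(a)] $h_j^{-1}(\{r<1/j\})=h_{j-1}^{-1}(\{r<1/j\})$, and $h_j=h_{j-1}$ outside this set.
\item[(b)] $\tau_i\circ h_j=\tau_i\circ h_{j-1}$ for $i<j$, and $\tau_j\circ h_j$ is of class $\CC^s$.
\item[(c)] All the fibers of $h_j$ have diameter $<1/j$.
\item[(d)] $d(h_j,h_{j-1})<\delta_j:=2^{-j}\min\{1,\eta_1,\ldots,\eta_{j-1}\}$.
\end{itemize}
Here $\eta_i>0$ is chosen, once $h_i$ is known, so that each continuous map $\eta_i$-close to $h_i$ has all its fibers of diameter $<1/i$. Such a number exists by (c) and compactness. By (a), the maps in (b) are all defined on $M_0/\sT$.

Suppose that $(h_{j-1},Y_{j-1})$ is given, with associated diffeomorphism $g$. Let $V$ be the set of points of $\{r<1/j\}\setminus Y_{j-1}$ near which $\tau_1,\ldots,\tau_{j-1}$ are all constant. It is open and contains $\Gamma\setminus Y_{j-1}$. As $Y_{j-1}$ is nowhere dense, there is a dyadic arc $I_j\subset J_j$ with $R_{I_j}\subset V$ and $\diam R_{I_j}<\delta_j/2$. Define
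\[
F:=f_{I_j}\circ g\ \text{ on }M\setminus h_{j-1}^{-1}(Y_{j-1}),\qquad F:=h_{j-1}\ \text{ on }M\setminus h_{j-1}^{-1}(R_{I_j}).
\]
These two open sets cover $M$, and the two definitions agree on their intersection. The pair $(F,Y_j)$ is admissible. The maps $F$ and $h_{j-1}$ differ only on $h_{j-1}^{-1}(R_{I_j})$, which both send into $R_{I_j}$. For $i<j$ the map $\tau_i$ is constant on the connected set $R_{I_j}$, so $\tau_i\circ F=\tau_i\circ h_{j-1}$. The map $\tau_j\circ F$ is of class $\CC^s$, because it equals $(\tau_j\circ f_{I_j})\circ g$ off $h_{j-1}^{-1}(Y_{j-1})$ and is constant near each point of that set. Thus $F$ satisfies (a) and (b), and $d(F,h_{j-1})<\delta_j/2$.

Let $V'$ be the set of points of $V\setminus Y_j$ near which $\tau_j$ is constant. It is open and contains $\Gamma\setminus Y_j$, hence all the points over which $F$ is not injective. Apply Lemma \ref{shrink} to $F$ and $V'$, with $\veps:=\min\{1/j,\delta_j/2\}$, and put $h_j:=F\circ\phi$. The pair $(h_j,Y_j)$ is admissible, and (a), (c) and (d) hold.

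The diffeomorphism $\phi$ has compact support in $F^{-1}(V')$, and no component of this open set is compact. So $\phi$ preserves each component. For $i\leq j$ the map $\tau_i\circ F$ is constant on each of them, whence $\tau_i\circ h_j=\tau_i\circ F$. This gives (b).

\noindent{\sc Step III.} \emph{The limit homeomorphism.} By (d), the maps $h_j$ converge uniformly to a surjective map $h$ with $d(h,h_i)<\eta_i$ for each $i\geq1$. Hence $h$ is injective, so it is a homeomorphism. By (a), it is a diffeomorphism over $X\setminus\Gamma$. By (b), each $\tau_j\circ h=\tau_j\circ h_j$ is of class $\CC^s$ on $M_0/\sT$.

The differences $\tau_j-\tau_1$ are well-defined real functions on $\cH\times\T$, bounded by $1$ up to an additive constant, which we remove by shifting each $\tau_j$ by an integer. Choose numbers $\veps_j>0$, with $\sum_{j\geq2}\veps_j<1$, that decrease so fast that the series
\[
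\tau:=\tau_1+\sum_{j\geq2}\veps_j(\tau_j-\tau_1)
\]
converges uniformly and, after composition with $h$, converges in $\CC^s$ on each compact subset of $M_0/\sT$. Then $\tau\circ h:M_0/\sT\to\T$ is of class $\CC^s$.

The function $\tau$ is a convex combination of all the $\tau_j$ with positive coefficients, and every open arc of $\Gamma$ contains some $I_j$. Therefore $\tau$ is strictly increasing in $t$. Consequently:
\begin{equation}\label{mono}
\text{\emph{For each $r\in[0,\infty)$, the map $t\mapsto\tau(r,t)$ is a homeomorphism of $\T$.}}
\end{equation}

\noindent{\sc Step IV.} \emph{Flattening the radial variable.} By Lemma \ref{flat} there exist $\CC^n$ homeomorphisms $\Psi$ from the smooth manifold $H$ onto the polyhedron $H\subset\R^q$, and $\Psi':\T\to\partial\Delta$. Given a continuous function $\rho:[0,\infty]\to[0,1]$ with $\rho(0)=0$ and $\rho(\infty)=1$, define the continuous map
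\[
G_\rho:X\to\Sigma^2H,\quad(p,r,t)\mapsto\big(\rho(r)\Psi(p),\,(1-\rho(r))\Psi'(\tau(r,t)),\,\rho(r)\big).
\]
It depends affinely on $\rho$. By \eqref{mono}, it is a homeomorphism if $\rho$ is strictly increasing.

For $j\geq2$ let $\rho_j$ be a smooth function that equals $0$ on $[0,1/j]$, equals $1$ on $[j,\infty]$, and is strictly increasing in between. The map $G_{\rho_j}\circ h$ is of class $\CC^s$ on the whole of $M$. Indeed, near $h^{-1}(\Gamma)$ it equals $(0,\Psi'\circ\tau\circ h,0)$. Near $h^{-1}(\{r=\infty\})$ it equals $(\Psi\circ p\circ h,0,1)$. On the remaining points all its ingredients are of class $\CC^s$.

Choose $a_j>0$ such that $\sum_ja_j=1$ and $\sum_ja_j\|G_{\rho_j}\circ h\|_{\CC^s}<\infty$. The function $\rho:=\sum_ja_j\rho_j$ is continuous and strictly increasing. We conclude that
\[
G_\rho\circ h=\sum_ja_j\,G_{\rho_j}\circ h:M\to\Sigma^2H
\]
is a $\CC^s$ homeomorphism, as required.\qed

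\subsection{Proof of Corollary \ref{approx}}
Let $g,g':\sph^n\to\Sigma^2H$ be homeomorphisms, with $g'$ of class $\CC^s$. By the stable homeomorphism theorem \cite{Ki}, the homeomorphism $(g')^{-1}\circ g$ of $\sph^n$ is isotopic to an isometry. By (C) it is a uniform limit of diffeomorphisms $\phi_j$. The $\CC^s$ homeomorphisms $g'\circ\phi_j$ converge uniformly to $g$.\qed

\subsection{Proof of Corollary \ref{fibration}}
The homeomorphism $h:M_0/\sT\to\cH\times\T$ of \S\ref{ss:proof} lifts to a homeomorphism $M_0\to X_0$. Compose it with the map $(p,r,t)\mapsto(p,r,\tau(r,t))$, which is a homeomorphism of $X_0$ by \eqref{mono}. The last component of the composition is of class $\CC^s$, and $M_0$ is diffeomorphic to $\R^n$.\qed

\section{Proof of Theorem \ref{main2}}\label{s4}

We use Bates' version of Sard's theorem \cite{Ba}: \emph{the critical values of a $\CC^{n-k,1}$ map from an $n$-manifold to $\R^k$, with $k<n$, form a null set}.

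Let $\pi:\Sigma^2H\to\Delta$ be the restriction of the linear projection onto the factor $\R^2$. The polyhedron $\Sigma^2H$ is homeomorphic to the quotient of $H\times\Delta$ that collapses $H\times\{y\}$ to a point for each $y\in\partial\Delta$. Under this homeomorphism $\pi$ corresponds to the second projection.

\subsection{Proof of (i)}
Suppose that $h$ is of class $\CC^{n-1,1}$. Let $\ell:\R^2\to\R$ be a linear function that is not constant on an edge $e$ of $\Delta$. Some interior point $y$ of $e$ is such that $\ell(y)$ is a regular value of $\ell\circ\pi\circ h$. The level set $\{\ell\circ\pi=\ell(y)\}$ is then a topological manifold of dimension $n-1\geq4$.

Near the point $\pi^{-1}(y)$, this level set is an open cone over $H$. A point of a manifold of dimension $\geq3$ has arbitrarily small simply connected punctured neighborhoods. As $\pi_1(H)\neq1$, the vertex of the cone does not, which is a contradiction.\qed

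\subsection{Proof of (ii)}
Suppose that $n=5$ and $h$ is of class $\CC^{3,1}$. We show that $\mu(H)=0$.

Let $z$ be an interior point of $\Delta$ that is a regular value of $\pi\circ h$. Then $N:=(\pi\circ h)^{-1}(z)$ is a $\CC^3$ submanifold of $\sph^5$ homeomorphic to $H$. After applying a $\CC^1$ diffeomorphism of $\sph^5$, we may assume that $N$ is smooth. It is then diffeomorphic to $H$. The complement $\sph^5\setminus N$ is homeomorphic to $\pi^{-1}(\Delta\setminus\{z\})$, which deformation retracts onto the circle $\pi^{-1}(\partial\Delta)$. So the infinite cyclic cover of $\sph^5\setminus N$ is contractible.

Let $W\subset\sph^5$ be a connected Seifert hypersurface of $N$. It is spin, so $\mu(H)$ is the class of $\operatorname{sign}(W)/8$ modulo $2$. Let $V$ be the Seifert matrix of $W$ on $H_2(W;\Q)$. Up to sign, the intersection form of $W$ is $V+V^T$. In the Mayer--Vietoris sequence of the infinite cyclic cover, the map
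\[
H_2(W;\Q)\otimes\Q[t,t^{-1}]\to H_2(\sph^5\setminus W;\Q)\otimes\Q[t,t^{-1}]
\]
is given, up to a unit, by the square matrix $tV+V^T$ \cite{Le}. This map is surjective because the cover is contractible. Hence $\det(tV+V^T)$ is a nonzero monomial.

It follows that the Hermitian matrices $e^{i\theta}V+e^{-i\theta}V^T$ are nonsingular for all $\theta\in\R$, so they all have the same signature. Comparing $\theta=0$ with $\theta=\pi$, we get $\operatorname{sign}(W)=-\operatorname{sign}(W)$. Thus $\operatorname{sign}(W)=0$ and $\mu(H)=0$, as required.\qed

\begin{thebibliography}{FGP}

\bibitem[Ba]{Ba} S.M. Bates: Toward a precise smoothness hypothesis in Sard's theorem. \emph{Proc. Amer. Math. Soc.} {\bf117} (1993), 279--283.

\bibitem[Bi]{Bi} R.H. Bing: A homeomorphism between the 3-sphere and the sum of two solid horned spheres. \emph{Ann. of Math.} (2) {\bf56} (1952), 354--362.

\bibitem[Ca]{Ca} J.W. Cannon: Shrinking cell-like decompositions of manifolds. Codimension three. \emph{Ann. of Math.} (2) {\bf110} (1979), 83--112.

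\bibitem[Cb]{Cb} A. Carbone: Differentiable approximation of continuous locally definable maps that preserves the image. arXiv:2608.18966.

\bibitem[Ed]{Ed} R.D. Edwards: Suspensions of homology spheres. arXiv:math/0610573.

\bibitem[EK]{EK} R.D. Edwards, R.C. Kirby: Deformations of spaces of imbeddings. \emph{Ann. of Math.} (2) {\bf93} (1971), 63--88.

\bibitem[FG]{FG} J.F. Fernando, R. Ghiloni: Smooth approximations in PL geometry. \emph{Amer. J. Math.} {\bf144} (2022).

\bibitem[FGP]{FGP} J.F. Fernando, R. Ghiloni, W. Paw\l ucki: Strict $\mathcal C^\infty$-triangulation of subanalytic sets in low dimensions. arXiv:2611.16672.

\bibitem[Fr]{Fr} M.H. Freedman: The topology of four-dimensional manifolds. \emph{J. Differential Geom.} {\bf17} (1982), 357--453.

\bibitem[FQ]{FQ} M.H. Freedman, F. Quinn: Topology of 4-manifolds. Princeton University Press (1990).

\bibitem[FS]{FS} M.H. Freedman, M. Starbird: The geometry of the Bing involution. arXiv:2209.07597.

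\bibitem[Ha]{Ha} J. Harrison: $C^2$ counterexamples to the Seifert conjecture. \emph{Topology} {\bf27} (1988), 249--278.

\bibitem[HS]{HS} J. Heinonen, S. Semmes: Thirty-three yes or no questions about mappings, measures, and metrics. \emph{Conform. Geom. Dyn.} {\bf1} (1997), 1--12.

\bibitem[Ke]{Ke} M.A. Kervaire: Smooth homology spheres and their fundamental groups. \emph{Trans. Amer. Math. Soc.} {\bf144} (1969), 67--72.

\bibitem[Ki]{Ki} R.C. Kirby: Stable homeomorphisms and the annulus conjecture. \emph{Ann. of Math.} (2) {\bf89} (1969), 575--582.

\bibitem[KS]{KS} R.C. Kirby, L.C. Siebenmann: Foundational essays on topological manifolds, smoothings, and triangulations. \emph{Annals of Mathematics Studies} {\bf88}, Princeton University Press (1977).

\bibitem[Le]{Le} J. Levine: Polynomial invariants of knots of codimension two. \emph{Ann. of Math.} (2) {\bf84} (1966), 537--554.

\bibitem[Li]{Li} G.M. Lieberman: Regularized distance and its applications. \emph{Pacific J. Math.} {\bf117} (1985), 329--352.

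\bibitem[Mi]{Mi} J. Milnor: Lectures on the $h$-cobordism theorem. Princeton University Press (1965).

\bibitem[Mu]{Mu} S. M\"uller: Uniform approximation of homeomorphisms by diffeomorphisms. \emph{Topology Appl.} {\bf178} (2014), 315--319.

\bibitem[OP]{OP} J. Onninen, P. Pankka: Bing meets Sobolev. \emph{Selecta Math. (N.S.)} {\bf25} (2019).

\bibitem[Pa]{Pa} R.S. Palais: Extending diffeomorphisms. \emph{Proc. Amer. Math. Soc.} {\bf11} (1960), 274--277.

\bibitem[PW]{PW} P. Pankka, J.-M. Wu: Quasiregular cobordism theorem. arXiv:1904.09095.

\bibitem[ScS]{ScS} M. Scharlemann, L.C. Siebenmann: The Hauptvermutung for smooth singular homeomorphisms. \emph{Manifolds---Tokyo 1973}, 85--91, University of Tokyo Press (1975).

\bibitem[Se]{Se} S. Semmes: Real analysis, quantitative topology, and geometric complexity. \emph{Publ. Mat.} {\bf45} (2001), 265--333.

\bibitem[S1]{S1} L.C. Siebenmann: Are nontriangulable manifolds triangulable? \emph{Topology of manifolds}, 77--84, Markham, Chicago (1970).

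\bibitem[S2]{S2} L.C. Siebenmann: Approximating cellular maps by homeomorphisms. \emph{Topology} {\bf11} (1972), 271--294.

\bibitem[SS]{SS} L.C. Siebenmann, D. Sullivan: On complexes that are Lipschitz manifolds. \emph{Geometric topology}, 503--525, Academic Press, New York (1979).

\bibitem[St]{St} J. Stallings: The piecewise-linear structure of Euclidean space. \emph{Proc. Cambridge Philos. Soc.} {\bf58} (1962), 481--488.

\bibitem[Wh]{Wh} H. Whitney: A function not constant on a connected set of critical points. \emph{Duke Math. J.} {\bf1} (1935), 514--517.

\end{thebibliography}

\end{document}
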